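\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Non-intersecting random walks at arbitrary density]
{Non-intersecting random walks at arbitrary density: regularity of the edge and the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take $N$ random walks of $T$ steps, with arbitrary initial and final points, conditioned to keep their order. The step density is $e^{-V}$, with $V''$ between two positive constants, and no determinantal formula is available. We prove that if the limit shape of the top path bends somewhere before and somewhere after a given time, then it is $C^2$ with non-zero curvature at that time, and the top paths converge there to the Airy line ensemble. Nothing else is assumed about $N$ or the end points, and the density of paths need not be small. For coinciding or equally spaced end points the Airy line ensemble appears at all times, whenever $N\to\infty$ and $N=O(T)$.
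\end{abstract}

\maketitle

\section{Introduction}

Let $V\in C^2(\R)$ satisfy $\Lambda^{-1}\le V''\le\Lambda$. We study $N$ random walks with step density proportional to $e^{-V}$. They have prescribed positions $X_1(t)\ge\dots\ge X_N(t)$ at $t=0$ and $t=T$, and are conditioned to keep their order in between. With $\nabla x(t)=x(t+1)-x(t)$, their joint density is proportional to
\begin{equation}\label{model}
\prod_{i=1}^N\prod_{t=0}^{T-1}e^{-V(\nabla X_i(t))}
\prod_{t=1}^{T-1}\mathbf 1\{X_1(t)>\dots>X_N(t)\}.
\end{equation}
We interpolate the paths linearly and write $m_i(t)=\E X_i(t)$. The paths can be read as the level lines of a random surface. The region above $X_1$ is then a facet, or frozen region.

For simple symmetric steps and equally spaced end points, the analogous measure is a random rhombus tiling of a hexagon. Johansson, \cite{Jo}, computed its correlation kernel, and raised the problem of proving that the top path converges to the Airy process, \cite{PS}, when $N$ and $T$ are proportional. This is now known for the hexagon, \cite{Pe}, and for general polygons, \cite{AHpol}. See also \cite{DNV} for other solvable walks and \cite{Li} for alternating sign matrices. All these models have an exact algebraic structure. The physical prediction, \cite{FPS}, is that this structure is irrelevant: a curved facet edge should always have Airy fluctuations, on scales fixed by its curvature and by the diffusion constant of a single path.

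For general steps the published results that we know need very few paths. Baik and Suidan, \cite{BS}, obtained the Tracy--Widom law for bridges when $T$ is more than exponential in $N$. Denisov, FitzGerald and Wachtel, \cite{DFW}, obtained the Airy line ensemble for $N=T^\alpha$, $\alpha<3/50$. They treat continuous time walks which start close together and are conditioned to stay ordered forever. Both papers allow more step distributions than we do, and both approximate the whole system by Brownian motions. When $N$ is proportional to $T$, neighbouring paths in the bulk are at distance of order one, so that no such approximation is possible and the limit shape is not explicit.

In this paper we prove the prediction for the model (\ref{model}), at any density and for any end points. The precise statement is theorem \ref{main}. Suppose that $m_1$, rescaled, converges to a function $f$. Then $f$ consists of at most two straight pieces, one at each end, and of an arc between them which is $C^2$ with non-zero curvature. At every point of this open arc the top paths converge to the Airy line ensemble, with the predicted constants. For the boundary conditions of the hexagon there are no straight pieces, whatever the ratio $N/T$; see corollary \ref{cor}.

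The limit is identified by the characterization theorem of Aggarwal and Huang, \cite{AH}. They ask whether its hypotheses can be verified for general random surfaces by an induction on scales, like the one used in the bulk for tilings in \cite{Ag}. We do this in three steps. In the next section we compare dilute walks with Brownian motions. In section 3 we show that the edge is macroscopically regular, although we know nothing about the bulk. The key is to count the sign changes between the top path and a small auxiliary family of walks. In the last section we descend to the microscopic scale by improvement of flatness, in the spirit of \cite{Sa}, and prove a variance bound, using an inequality from \cite{MP}. This bound gives tightness and removes the random shift left open in \cite{AH}. We end with some remarks on the assumptions.

\section{General framework and non-intersecting Brownian motions}

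\subsection{General framework}

Constants $c,C>0$ depend on $\Lambda$ and on quantities that have been explicitly fixed. The potential $V$ may vary with $T$. We do not indicate the rounding of times and indices to integers.

For $v\in\R$, let $\sigma_v^2$ be the variance of the density proportional to $e^{\lambda x-V(x)}$ that has mean $v$. Then $\Lambda^{-1}\le\sigma_v^2\le\Lambda$. Since the third cumulants are bounded, $\sigma_v$ is Lipschitz in $v$. The tilt does not change the law of a bridge. Hence $(X_i(t)-vt)/\sigma_v$ is again of the form (\ref{model}), with centered steps of variance one and with $\Lambda^2$ in place of $\Lambda$. All our estimates are therefore uniform in the slope. The class of models is also invariant under the reflection $X_i\mapsto-X_{N+1-i}$. An ensemble with a common initial point and a common final point is called a \emph{watermelon}.

We call $(i,t)$ a site and $i$ its row, and set $X_0=+\infty$, $X_{N+1}=-\infty$. For a set $D$ of sites, $\partial D$ is the set of nearest neighbours of $D$ outside $D$, row $0$ excluded. The conditional law of $X$ on $D$ depends only on the values on $\partial D$. We will sometimes also condition on \emph{obstacles}, that is, on upper and lower bounds at individual sites. We use four standard facts. The first two hold for Brownian paths as well.

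\smallskip
(M) \emph{Monotonicity.} The conditional law on $D$ is stochastically increasing in the boundary values and in the obstacles. This is Holley's inequality, \cite{KR}.

(C) \emph{Concentration.} Let $\PP$ be the law of independent bridges conditioned on a convex set. It is uniformly log-concave in the increments. So if $F$ is $L$-Lipschitz for the Euclidean norm of the increments, then, see \cite{Le},
\[
\PP(|F-\E F|>u)\le2e^{-cu^2/L^2},\qquad|\E'F-\E F|\le CL\sqrt{\Ent(\PP'|\PP)}
\]
for any law $\PP'$. By chaining, the oscillation of $X_i-m_i$ over a time $\tau$ has Gaussian tails on the scale $\sqrt\tau$. In particular, $n\ge10$ given rows all stay within $C\sqrt{T\log n}$ of their means with probability at least $1-1/n$. An unconditioned, or free, bridge has exchangeable increments, so its mean is its chord.

(L) \emph{Local limit theorem.} For centered steps of variance one and large $L$, the density $p_L$ of the sum of $L$ steps and the corresponding Gaussian density $\varphi_L$ satisfy
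\[
|\log(p_L/\varphi_L)(x)|\le CL^{-1/2}(1+|x|^3L^{-3/2}),\qquad x\in\R .
\]
To see this, tilt to mean $x/L$ and use the local limit theorem at the mean. The rate function has the Lipschitz second derivative $\sigma_v^{-2}$.

(T) \emph{Tubes.} If $x$ is a free bridge of length $\tau$ with chord $\ell$, if $\phi$ vanishes at both ends, and if $d>0$, then
\[
-\log\PP(\max|x-\ell-\phi|\le d)\le C(1+\tau/d^2+\|\nabla\phi\|_2^2).
\]
For $\phi=0$ this is the usual small ball bound, obtained by confining $x$ at the multiples of $1\vee cd^2$. Let $p$ be the probability of this straight tube. By Jensen's inequality, shifting the tube by $\phi$ costs at most $C\|\nabla\phi\|_2^2$ plus the conditional mean of $\sum\nabla\phi\,V'(\nabla x)$. This sum has mean zero by exchangeability, so by (C) its conditional mean is at most $C\|\nabla\phi\|_2\sqrt{-\log p}$.

\begin{claim}\label{rough}
The function $m_1$ is concave. Let $a\le t\le b$, $d=\min(t-a,b-t)$, $h\le N$, and let $\bar m_h$ be the chord of $m_h$ over $[a,b]$. Then
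\begin{equation}\label{chord}
m_h(t)\ge\bar m_h(t)-C\sqrt{hd}.
\end{equation}
If an affine function $\ell$ dominates $m_1$ at $a$ and $b$, and dominates $m_{h+1}$ on $[a,b]$, then
\begin{equation}\label{outlier}
m_1(t)\le\ell(t)+C\sqrt{h(b-a)}+C\sqrt T .
\end{equation}
The last bound also holds with obstacles, if the lower ones lie below $\ell$.
\end{claim}

\begin{proof}
Removing the lower paths shows, by (M), that $m_1$ lies above its chords.

Consider $h$ paths of length $\tau$ which start and end on a line $\ell$ and stay above it. Let $e(h)=\E\max(X_1-\ell)$ and $e(0)=0$. Raise the end points so that they have spacing $3\sqrt{\tau/h}$. By (T), free bridges now satisfy the constraints with probability at least $e^{-Ch^2}$. The function $h^{-1}\sum_i\max(X_i-\ell)$ is $\sqrt{\tau/h}$-Lipschitz, so by (C) its mean is at most $C\sqrt{h\tau}$. Hence the same is true of the maximum of path number $\lceil h/2\rceil$. Conditioning on that path and using (M) gives $e(h)\le C\sqrt{h\tau}+e(\lceil h/2\rceil-1)$. Thus $e(h)\le C\sqrt{h\tau}$, and (\ref{outlier}) follows from (M) and (C).

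For a watermelon with $h$ paths and chord $0$, conditioning at time $2t$ now gives $m_1(t)\le\frac12m_1(2t)+C\sqrt{ht}$. By iteration and reflection,
\begin{equation}\label{melonrough}
|m_i(t)|\le C\sqrt{h\min(t,\tau-t)},\qquad 1\le i\le h.
\end{equation}
To get (\ref{chord}), lower the end points of the first $h$ paths to $X_h(a)$ and $X_h(b)$, remove the other paths, and use (\ref{melonrough}).
\end{proof}

\subsection{Non-intersecting Brownian motions}

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble, \cite{PS}, \cite{CH}. An ordered family of continuous paths has the Brownian Gibbs property if any consecutive paths on a bounded interval are, given everything else, Brownian bridges conditioned to preserve the order.

\begin{theorem}[Aggarwal and Huang, \cite{AH}]\label{AHthm}
Let $\mathcal X_1>\mathcal X_2>\cdots$ have the Brownian Gibbs property on $\R$, with variance $2$. Assume that for every $\eps>0$ there is a $K$ such that $\PP(|\mathcal X_1(t)+t^2|\le\eps t^2+K)\ge1-\eps$ for all $t$. Then $\mathcal X_i(t)=\mathcal A_i(t)-t^2+\alpha+\beta t$ in law, with $(\alpha,\beta)$ random and independent of $\mathcal A$.
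\end{theorem}

A \emph{frame} consists of a site $(i_0,t_0)$, a height $x_0$, a slope $v$, a number of paths $n$ and a spacing $g$. Its time scale is $\tau=ng^2$. In the frame, an array $x_i(t)$ is represented by
\[
\hat x(s,y)=\frac{x_i(t)-x_0-v(t-t_0)}{\sigma_v\,ng},\qquad
s=\frac{t-t_0}\tau,\quad y=\frac{i-i_0}n .
\]
It is an \emph{edge frame} if $i_0=1$. In these variables the equation for Brownian limit shapes, see \cite{AH}, is
\begin{equation}\label{pde}
\Phi_{ss}+\pi^2\Phi_y^{-4}\Phi_{yy}=0 .
\end{equation}
We need three families of solutions, which we call \emph{profiles}. Each profile is considered on a closed rectangle $R$.

\smallskip
(P1) Translates in $(s,y)$ of
\[
\alpha+\beta s-\frac{\kappa s^2}{2(1+\gamma s)}-(1+\gamma s)\int_0^y(p+3\kappa z/\pi^2)^{-1/3}dz ,
\]
on a rectangle around the origin on which $1+\gamma s$ and $p+3\kappa y/\pi^2$ are positive. The five parameters are smooth coordinates for the values of $\Phi$, $\Phi_s$, $\Phi_y<0$, $\Phi_{sy}$ and $\Phi_{ss}$ at the origin.

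(P2) The functions $\alpha+\beta s+A_\kappa$ with $\kappa>0$, on $[s_1,s_2]\times[0,y_1]$, where
\[
A_\kappa(s,y)=-\tfrac12\kappa s^2-\tfrac12\kappa^{-1/3}(3\pi y)^{2/3},\qquad A=A_1 .
\]

(P3) The functions $\sqrt{(s+\eta)(1+\eta-s)/(1+2\eta)}\;\gamma_{\rm sc}(y)$ with $\eta>0$, on $[0,1]^2$. Here the semicircle law on $[-2,2]$ has mass $y$ to the right of $\gamma_{\rm sc}(y)$.
\smallskip

The families (P2) and (P3) are used only in edge frames. For each profile and large $n$ there is a family $\mathcal B$ with the Brownian Gibbs property, of variance $\sigma_v^2$, such that
\begin{equation}\label{brown}
\PP(|\hat{\mathcal B}-\Phi|\le Cn^{-1/2}\text{ on }R)\ge\tfrac12 .
\end{equation}
In the cases (P2) and (P3) it has no path above the row $y=0$.

Indeed, a Brownian watermelon with $K$ paths is the eigenvalue process of a Hermitian Brownian bridge. With probability $1-O(K^{-D})$, each GUE eigenvalue is within $K^\eps$ local spacings of its classical location, for any $\eps,D>0$, \cite{EYY}. By a net of times and Weyl's inequality this holds uniformly away from the end times. This gives (P3). Next take $K=n^{100}$, unit variance, and the time interval $[-S,S]$ with $S=(2K)^{1/3}$. Expanding the classical locations gives
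\[
\mathcal B_i(t)=S^2+A(t,i)+O(n^{0.01}i^{-1/3}),\qquad i\le n^2,\ |t|\le n .
\]
Brownian scaling now gives (P2). A shift of the index by $\pi^2pn/(3\kappa)$ gives (P1) for $\gamma=0$ and $\kappa\ge n^{-1/2}$. Reflection changes the sign of $\kappa$, and if $|\kappa|<n^{-1/2}$ we can replace $\kappa$ by $n^{-1/2}$. Finally, the map $x(s)\mapsto\alpha+\beta s+(1+\gamma s)x(s/(1+\gamma s))$ preserves Brownian bridges and their order.

\subsection{Comparison of dilute walks with Brownian motions}

It is important for us that $g$ may be a large constant in the next claim, while $n\to\infty$.

\begin{claim}\label{comparison}
Fix a profile $\Phi$ on $R$. There is a constant $C$, locally uniform in the parameters of $\Phi$, such that the following holds in any frame with $n\wedge g\ge C$. Let $X$ be an ensemble, possibly conditioned on its values outside a rectangle of sites, whose random part has time length at most $\tau n^{1/2}$. Let $m$ be its mean. Let $D$ be a set of random sites with $D\cup\partial D\subset R$, which in the case (P1) does not meet row $1$. Then, for both signs,
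\[
\max_D\pm(\hat m-\Phi)\le\max_{\partial D}\pm(\hat m-\Phi)+C(n\wedge g)^{-1/128}.
\]
\end{claim}

\begin{proof}
We may take $x_0=v=0$ and centered steps of variance one. Put $F_i(t)=ng\Phi(s,y)$. Then
\[
F_i-F_{i+1}\ge cg,\qquad|F_i'|\le C/g,\qquad F_i-F_{i+h}\le Cng(h/n)^{2/3}.
\]
We first construct walks $Y$ that follow $F$. Let $L=\lfloor g^{7/4}\rfloor$. Enlarge $R$ by a small fixed amount in both time directions, so that it covers times which we label $[0,JL]$. Pin the paths to $F$ at the two ends. Freeze the last row to be equal to $F$, and in the case (P1) also the first row. Impose the obstacles
\[
|Y_i(jL)-F_i(jL)|\le g\min(j,J-j).
\]
With these conditions, let $P_1$ be the law of walks ordered at all times, and $P_2$ the law of walks ordered only at the times $jL$. Let $P_4$ and $P_3$, respectively, be the corresponding Brownian laws.

Let $Z(u)$ be the probability that free bridges respect the obstacles and have gaps at least $u$ at the times $jL$. It is log-concave in $u$ by Pr\'ekopa's theorem, and $Z(cg)\ge e^{-Cn^2}$ by (T). Hence $Z(u)/Z(0)\ge e^{-Cn^2u/g}$ for $u=g^{15/16}$. Given the values at the times $jL$, there remain at most $Cn^2g^{1/4}$ independent bridges. Each stays within $u/3$ of its chord with probability at least $1-Ce^{-cg^{1/8}}$, and the frozen rows do so surely. The same argument applies to Brownian paths. Thus
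\begin{equation}\label{ent12}
\Ent(P_1|P_2)+\Ent(P_4|P_3)\le Cn^2g^{-1/16}.
\end{equation}

Under $P_2$ or $P_3$, compare $Y$ on $[0,(J-1)L]$ with an independent copy on $[L,JL]$. The boundary values and obstacles differ surely by at most $2g$. By (M) every increment $\Delta=Y_i(jL+L)-Y_i(jL)$ has $|\E\Delta|\le2g$, and then $\E|\Delta|^3\le Cg^3$ by (C). For the marginals at the times $jL$ we get from (L) that
\begin{equation}\label{ent23}
\Ent(P_2|P_3)\le(E_2-E_3)\sum\log(p_L/\varphi_L)(\Delta)\le Cn^2g^{1/4}g^3L^{-2}\le Cn^2g^{-1/4}.
\end{equation}
Between these times the means of the random rows are linear under both laws.

Let $e=Cg\sqrt n$ be the error in (\ref{brown}). Conditioned on $\mathcal B\ge F-e$, the family $\mathcal B+e$ dominates $P_4$ by (M), and it lies below $F+2e$ with probability at least $1/2$. The symmetric argument and (C) give $|E_4Y-F|\le Cg\sqrt n$. The functions $\sum_i\pm Y_i(t)$ are $Cng$-Lipschitz. So (\ref{ent12}), (\ref{ent23}) and (C) imply
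\[
\sum_i|E_1Y_i(t)-F_i(t)|\le C\delta n^2g,\qquad\delta=(n\wedge g)^{-1/32}.
\]
Among any $h=\delta^{1/2}n$ consecutive rows there is therefore one with error at most $C\delta^{1/2}ng$ at time $t$. Since the rows are ordered, all errors are at most $C\delta^{1/3}ng$. The only exception is the upper bound for the first $h$ rows in the cases (P2) and (P3). There $F_1$ is concave, and (\ref{outlier}) with a raised tangent of $F_1$ bounds the error by $C\delta^{1/4}ng$.

Put $w=C\delta^{1/4}$ and let $Y$ have law $P_1$. By (C), each of the events $|\hat Y-\Phi|\le w$ and $|\hat X-\hat m|\le w$ on $R$ has probability at least $9/10$. Suppose that $\lambda=\max_D(\hat m-\Phi)$ exceeds the maximum over $\partial D$ by more than $5w$. Condition $X$ on the event that $\hat X\le\Phi+\lambda+w$ on $D$ and $\hat X\le\Phi+\lambda-4w$ on $\partial D$. Condition $Y$ on $\hat Y\ge\Phi-w$ on $\partial D$. On $R$ the obstacles of $\hat Y$ are farther than $4w$ from $\Phi$. Hence (M) shows that $\hat Y+\lambda-3w$ dominates $\hat X$ on $D$. But at a site where $\lambda$ is attained, $\hat X\ge\Phi+\lambda-w$ and $\hat Y+\lambda-3w\le\Phi+\lambda-2w$, each with conditional probability at least $9/10$. This is a contradiction. The other sign is treated in the same way.
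\end{proof}

\begin{claim}\label{melon}
For a watermelon with $h$ paths on $[0,\tau]$, whose chord $\ell$ has slope $v$,
\[
m_1(t)=\ell(t)+(2+o(1))\,\sigma_v\sqrt{ht(\tau-t)/\tau},
\]
uniformly as $h\to\infty$ and $\min(t,\tau-t)/h\to\infty$.
\end{claim}

\begin{proof}
Use claim \ref{comparison} with (P3), $n=h$, $g=\sqrt{\tau/h}$ and small $\eta$. This gives $\hat m\le\sqrt{s(1-s)}\gamma_{\rm sc}(y)+o(1)$, and reflection gives the opposite bound. The claim follows when $t/\tau$ stays away from $0$ and $1$. If $t/\tau\to0$, condition at time $Mt$, with $M$ large and fixed. By (M), the paths lie between the watermelons on $[0,Mt]$ that end at $X_h(Mt)$ and at $X_1(Mt)$. By (\ref{melonrough}) and (C), the chords of these differ from $\ell$ at time $t$ by $O(\sqrt{ht/M})$ in $L^1$. Apply the first case and let $M\to\infty$.
\end{proof}

As in the proof of (\ref{chord}), it follows for a general ensemble that
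\begin{equation}\label{push}
m_1(t)\ge\bar m_h(t)+c\sqrt{hd}\qquad\text{if }h\ge C\text{ and }d\ge Ch .
\end{equation}

\section{The shape of the edge}

\subsection{The main theorem}

Let $T\to\infty$ along some sequence. The number $N$ and the end points may depend on $T$ in any way. Let $H=H_T$ satisfy $H/\sqrt T\to\infty$ and $H=O(T)$, and assume that
\begin{equation}\label{shape}
f(s)=\lim_{T\to\infty}\frac{m_1(sT)-m_1(T/2)}H
\end{equation}
exists and is finite for $0<s<1$. Then $f$ is concave, and $\nu=-f''$ is a positive measure on $(0,1)$. Let $(s_-,s_+)$ be the interior of the convex hull of the support of $\nu$. Thus $f$ is affine on $(0,s_-)$ and on $(s_+,1)$.

\begin{theorem}\label{main}
On $(s_-,s_+)$ the function $f$ is $C^2$ and $f''<0$. For $s\in(s_-,s_+)$ put
\begin{equation}\label{scales}
v=f'(s)\frac HT,\quad\kappa=-f''(s)\frac H{T^2},\quad
\mathsf a=\Big(\frac{\sigma_v^4}{2\kappa}\Big)^{1/3},\quad\mathsf b=\frac{2\mathsf a^2}{\sigma_v^2}.
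\end{equation}
Then
\begin{equation}\label{limit}
\frac{X_i(sT+\mathsf bt)-m_1(sT+\mathsf bt)}{\mathsf a}\ \longrightarrow\ \mathcal A_i(t)-\E\mathcal A_1(0)
\end{equation}
in distribution, jointly in $i\ge1$ and for locally uniform convergence in $t$.
\end{theorem}

\begin{corollary}\label{cor}
Let $N\to\infty$ and $N=O(T)$, and assume that $X_1-X_i\le Ci\sqrt{T/N}$ at times $0$ and $T$. This includes coinciding end points and end points with a fixed spacing. Then (\ref{limit}) holds for every $0<s<1$, with some $\mathsf a\asymp T^{1/2}N^{-1/6}$ and $\mathsf b\asymp TN^{-1/3}$.
\end{corollary}

The proofs occupy this section and the next. We may assume that $s_-<s_+$. Then (\ref{outlier}) with $h=N$ shows that
\begin{equation}\label{many}
N\ge cH^2/T .
\end{equation}

\subsection{The curvature is a doubling measure}

The next claim adapts a classical argument about the nodal sets of solutions of elliptic equations in the plane.

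\begin{claim}\label{sturm}
Let $Y$ be a watermelon with $10\le h<N$ paths on $[a,b]\subset[0,T]$, with $Y_1(a)\ge m_1(a)$ and $Y_1(b)\ge m_1(b)$. Put $u_i=m_i-\E Y_i$ and $w=C\sqrt{T\log h}$. Then there are no $t_1<t_2<t_3$ in $(a,b)$ with
\[
u_1(t_1)>w,\qquad u_1(t_2)<-w,\qquad u_1(t_3)>w .
\]
\end{claim}

\begin{proof}
We have $u\le0$ at times $a$ and $b$ in the first $h$ rows, and $u_{h+1}=+\infty$. Let $D$ be a set of sites in these rows with times in $(a,b)$. With probability $9/10$ each, the first $h$ rows of $X$ and of $Y$ are within $w/4$ of their means. Conditioning on this on $\partial D$ and using (M), we obtain
\begin{equation}\label{maxpr}
\max_D\pm u\le\max_{\partial D}\pm u+w .
\end{equation}
Suppose that $t_1,t_2,t_3$ exist. By (\ref{maxpr}), the components of $\{u>0\}$ that contain $(1,t_1)$ and $(1,t_3)$ both reach row $h$. So they separate $(1,t_2)$ from the times $a$ and $b$. The component $D$ of $\{u<0\}$ that contains $(1,t_2)$ then has $u\ge0$ on $\partial D$. This contradicts (\ref{maxpr}).
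\end{proof}

\begin{claim}\label{doubling}
On $(s_-,s_+)$ the measure $\nu$ has no atoms and has full support. There is a constant $C$ such that, in any compact subinterval, $\nu(I)\le C\nu(I')$ for all sufficiently short adjacent intervals $I,I'$ of equal length.
\end{claim}

\begin{proof}
Let $s$ lie in a compact subset of $(0,s_+)$. We show that for small $r$
\begin{equation}\label{onesided}
\nu((s,s+r])\ge\eps\delta,\qquad\delta=\min(\nu([s-r,s]),\delta_0).
\end{equation}
Here $\eps>0$ is absolute, while $\delta_0>0$ may depend on $f$, on the compact set and on $\sup H/T$. This excludes atoms and gaps in the support, and together with its mirror image it proves the claim.

Let $\tilde f(x)=f(s+x)-f(s)-f'(s+)x$. Then $\tilde f(-2r)\le-\delta r$. Since $\nu$ has mass to the right of the compact set, there is a $b\ge c$ with $s+b<1$ and $\tilde f(b)\le-c$. If (\ref{onesided}) fails, then $-\eps\delta r\le\tilde f\le0$ on $[0,r]$. Put
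\[
\psi(x)=\ell(x)+\theta\delta\sqrt{r(x+2r)(b-x)/(b+2r)},
\]
with the affine function $\ell$ chosen so that $\psi(0)=\psi(r)=-\psi(r/2)$. Then $\psi(r/2)\ge c\theta\delta r$ and $|\ell(x)|\le C\theta\delta(r+|x|)$, with absolute constants. If $\theta$ is a small absolute constant and $\delta_0$ is small, then $\ell>\tilde f$ at $-2r$ and at $b$.

Take a watermelon on $[(s-2r)T,(s+b)T]$ whose chord corresponds to $\ell$, and let $v$ be its slope. Let the number of paths be given by $2\sigma_v\sqrt{hT}=\theta\delta\sqrt r\,H$. Then $h\to\infty$ and $\sqrt{T\log h}=o(H)$. If $\delta_0$ is small, then $h<N$ by (\ref{many}), and $rT/h\ge c\delta_0^{-2}$ is large. By claim \ref{melon}, the rescaled mean of the top path is within $\psi(r/2)/2$ of $\psi$ on $[0,r]$. For $\eps$ small compared with $\theta$, the points $x=0,r/2,r$ now contradict claim \ref{sturm}.
\end{proof}

Recall that for a doubling measure $\mu$ and intervals $J\subset I$,
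\begin{equation}\label{power}
c(|J|/|I|)^C\le\mu(J)/\mu(I)\le C(|J|/|I|)^c .
\end{equation}

\subsection{A Liouville theorem}

Let $G(s,y)$, $s\in\R$, $y\ge0$, be non-increasing in $y$ and locally equicontinuous in $s$. We call $G$ an \emph{entire solution} if the following hold.

\smallskip
(a) The measure $\mu=-G_{ss}(\cdot,0)$ is a non-zero doubling measure on $\R$.

(b) If $d=d(s,y)$ solves $d\,\mu([s-d,s+d])^2=y$, then
\begin{equation}\label{depth}
c\sqrt{yd}\le G(s,0)-G(s,y)\le C\sqrt{yd}.
\end{equation}

(c) For $y>0$, the functions $\overline G=G(s,y-)$ and $\underline G=G(s,y+)$ are a viscosity subsolution and supersolution of (\ref{pde}), for test functions with negative $y$-derivative.

\begin{claim}\label{liouville}
Every entire solution has the form $\alpha+\beta s+A_\kappa$.
\end{claim}

\begin{proof}
We first show that $G$ is smooth for $y>0$ and that, with $\rho=-1/G_y$,
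\begin{equation}\label{gradient}
\rho\asymp\mu([s-d,s+d]),\qquad|G_s(s,y)-G_s(s,0)|\le C\rho .
\end{equation}
The assumptions and (\ref{gradient}) are invariant under translation in $s$, addition of affine functions of $s$, and the scalings $(\lambda\lambda')^{-1/2}G(\lambda s,\lambda'y)$. So it suffices to work at the point $(0,1)$, with $d(0,1)=1$ and $G(0,0)=G_s(0,0)=0$.

We use the two-point method of Ishii and Lions, \cite{IL}. Suppose that $\overline G(s,y)-\underline G(s,y')-\omega(s,y,y')$ has a local maximum at a point where $\omega_y<0<\omega_{y'}$. Then
\begin{equation}\label{twopoint}
\omega_{ss}+\pi^2D^2_{y,y'}\omega(\xi,\xi)\ge0,\qquad\xi=(-\omega_y^{-2},\omega_{y'}^{-2}).
\end{equation}
To see this, double the variable $s$ and apply \cite[Theorem 3.2]{CIL}. Test the resulting matrix inequality on $\partial_s+\partial_{s'}$ and on $\xi$, and use (c). If $G$ is continuous, the opposite inequality holds at a local minimum.

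Let $B=\sup_{|s|\le S}(G(s,0)-G(s,3))$. If $|s|\le S$ and $d(s,3)\ge\eps S$, then (\ref{power}) gives $3\ge c(\eps)S$. Hence $B=o(\sqrt S)$ as $S\to\infty$, uniformly in $G$. On the set $|s|\le S$, $|y-1|\le\frac12$, $0\le y'-y\le1$, take
\[
\omega=B\big[s^2/S^2+4(y-1)^2+20(y'-y)-5(y'-y)^2\big].
\]
The function $\overline G(s,y)-\underline G(s,y')-\omega$ is non-positive on all faces except possibly $y'=y$. A positive maximum on that face is still a local maximum, because $\overline G(s,y)\le\underline G(s,y')$ for $y'<y$. Both $-\omega_y$ and $\omega_{y'}$ lie in $[6B,24B]$. So at a positive maximum (\ref{twopoint}) gives $2B/S^2\ge cB^{-3}$, which is false for a large constant $S$. Thus $\overline G(0,1)-\underline G(0,y')\le C(y'-1)$ for $1\le y'\le2$. In particular $G$ is continuous.

By (\ref{depth}) and (\ref{power}) there is a constant $M$ such that, for $|s|\le1$, both $G(s,1/M)-G(s,\frac12)$ and $G(s,\frac32)-G(s,M)$ are at least $c$. On the set $|s|\le1$, $1/M\le y\le\frac32$, $\frac12\le y'\le M$, $y\le y'$, take
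\[
\omega=\eta\big[(\tfrac32-y)(y'-\tfrac12)-\tfrac14-2Ms^2\big].
\]
For small $\eta$, the function $G(s,y)-G(s,y')-\omega$ is non-negative on the boundary. At a negative minimum we have $\omega>0$, so that $\omega_y<0<\omega_{y'}$. The left side of (\ref{twopoint}) is then at least $c\eta^{-3}-4M\eta>0$, a contradiction. Thus $G(0,1)-G(0,y')\ge\eta(y'-1)/2$ for $1\le y'\le M$.

We have shown that $-G_y$ lies between two positive constants near $(0,1)$. There $G$ is a viscosity solution of a uniformly elliptic equation $G_{ss}+a(G_y)G_{yy}=0$ with $a$ smooth. On a small disc this equation has a smooth solution $\Phi$ with the boundary values of $G$, and $\Phi$ satisfies an interior gradient estimate, \cite[Chapter 12]{GT}. Comparison with $\Phi\pm\eps s^2$ shows that $G=\Phi$. This proves (\ref{gradient}).

We now pass to the complex Burgers equation, as in \cite{Ma}, \cite{KO}. Put $F=G_s+\mathrm i\pi\rho$ and $\mathcal D=\partial_s-\mathrm i\pi\rho^2\partial_y$. Then $\mathcal DG=F$, and (\ref{pde}) gives $\mathcal DF=0$. Hence $F$ and $G-sF$ are holomorphic for the complex structure defined by the elliptic vector field $\mathcal D$.

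By (\ref{gradient}), $F$ extends continuously to $y=0$. There it equals $G_s(s,0)$, which is a homeomorphism of $\R$ by (\ref{power}). If $F$ is bounded, then so is $G_s(s,0)$, hence $s$, and then also $d$ and $y$. So $F$ is a proper map between closed half-planes which maps boundary homeomorphically onto boundary. It therefore has degree one, and is a conformal bijection onto the upper half-plane.

The function $Q=(G-sF)\circ F^{-1}$ is holomorphic and has real boundary values, so it extends to an entire function. We have $\operatorname{Im}Q(F)=-s\operatorname{Im}F$, and $|s|\le C(1+|F|)^C$ by (\ref{power}) and (\ref{gradient}). Hence $Q$ is a polynomial. For real $x$, the roots of $Q=x$ in the upper half-plane correspond to the $y>0$ with $G(0,y)=x$. There is no such root for $x>G(0,0)$, which forces $\deg Q\le2$. There is one for $x<G(0,0)$, so $\deg Q=2$. The identity for $\operatorname{Im}Q$ now says that $G_s=\beta-\kappa s$. Then (\ref{pde}) gives $\pi^2\rho^3=3\kappa y$, and the claim follows.
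\end{proof}

\subsection{The Pokrovsky--Talapov law}

For $s_0\in(s_-,s_+)$ and small $r>0$, consider the edge frame with
\begin{equation}\label{macroframe}
t_0=s_0T,\quad x_0=m_1(t_0),\quad v=f'(s_0)\frac HT,\quad\tau=rT,\quad
g=\frac{2\sigma_vT}{H\,\nu([s_0-r,s_0+r])}.
\end{equation}
For fixed $r$ we have $n=\tau/g^2\to\infty$ as $T\to\infty$. As $r\to0$ we have $g\to\infty$ and $n/N\to0$, uniformly in $T$.

\begin{claim}\label{PT}
Locally uniformly in $s_0$,
\[
\lim_{r\to0}\ \limsup_{T\to\infty}\ \sup_{|s|\le2,\ 0\le y\le2}|\hat m-A|=0 .
\]
\end{claim}

\begin{proof}
If not, take a sequence of counterexamples in which $r\to0$ and $T$ grows as fast as we please. By claim \ref{doubling} we may assume that $\hat m(\cdot,0)$ converges to a function $G(\cdot,0)$ satisfying (a), with $G(0,0)=G_s(0,0)=0$ and $\mu([-1,1])=2$. The bounds (\ref{chord}), (\ref{outlier}) and (\ref{push}) hold for $\hat m$, with $y$ in place of $h$, up to errors $o(1)$.

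We check that (\ref{depth}) holds for $\hat m$ up to $o(1)$. Fix $(s,y)$, let $d=d(s,y)$, and subtract the tangent of $G(\cdot,0)$ at $s$. On $[s,s+Md]$ the function $G(\cdot,0)$ exceeds its chord somewhere by $cM\sqrt{yd}$. For a large constant $M$ this is more than $C\sqrt{yMd}$. By (\ref{outlier}), row $y$ must rise above the chord at some time in this interval, and there it is at least $-C\sqrt{yd}$. The same is true on $[s-Md,s]$. Now (\ref{chord}) gives $\hat m(s,y)\ge-C\sqrt{yd}$, which is the upper bound in (\ref{depth}). Next, (\ref{push}) on $[s,s+d]$ at the time $s+\theta d$ gives
\[
0\ge(1-\theta)\hat m(s,y)-C\theta\sqrt{yd}+c\sqrt{\theta yd}-o(1).
\]
A small $\theta$ yields the lower bound.

Since $\hat m$ is locally bounded, (\ref{chord}) shows that its rows are locally uniformly H\"older in $s$. As $\hat m$ is monotone in $y$, a subsequence converges to a function $G$. The upper and lower relaxed limits of $\hat m$ are $\overline G$ and $\underline G$.

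To verify (c), suppose that $\phi$ touches $\overline G$ from above at $z$, with $\phi_y<0$ and $\phi_{ss}+\pi^2\phi_y^{-4}\phi_{yy}<0$. Choose $\Phi$ in (P1) with the same value, gradient and mixed derivative at $z$, and with $\Phi_{ss}$ slightly larger than $\phi_{ss}$. Then also $\Phi_{yy}>\phi_{yy}$, so $\overline G-\Phi$ has a strict local maximum at $z$. This contradicts claim \ref{comparison} on a small square. The argument for $\underline G$ is the same.

By claim \ref{liouville} and the normalization, $G=A$. The convergence is locally uniform up to $y=0$, by monotonicity in $y$.
\end{proof}

\section{The Airy line ensemble}

\subsection{Improvement of flatness}

The \emph{box} of an edge frame is the set of sites with $|s|\le1$ and $0\le y\le1$, and its model is $\Phi^0=A$. A \emph{bulk frame} has the box $|s|,|y|\le1$, which should not meet row $1$, and the model $\Phi^0=-y$. A frame is \emph{$\eps$-flat} if $|\hat X-\Phi^0|\le\eps$ on the box and on its boundary.

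\begin{claim}\label{improve}
There are $\theta,\eps_*\in(0,\frac12)$ with the following property. Suppose that $(n\wedge g)^{-1/200}\le\eps\le\eps_*$. Condition on the values outside the box, and assume that $|\hat X-\Phi^0|\le\eps$ on its boundary. These values determine a frame of the same kind, at the same site, which is $\eps/2$-flat with probability at least $1-1/n$. It has $v'=v+O(\eps/g)$ and
\begin{align*}
n'&=\theta^3n,& g'&=\theta^{-1}g(1+O(\eps))&&\text{for an edge frame},\\
n'&=\theta n,& g'&=g(1+O(\eps))&&\text{for a bulk frame}.
\end{align*}
\end{claim}

\begin{proof}
It suffices to find the new frame along a subsequence of any sequence with $\eps\to0$. Let $m$ be the conditional mean and $u=(\hat m-\Phi^0)/\eps$. The error in claim \ref{comparison} is $o(\eps)$, so $|u|\le1+o(1)$. In the edge case put $\zeta=(3\pi y)^{1/3}$ and $\omega=\zeta$. In the bulk case put $\zeta=y/\pi$ and $\omega=1$. The linearization of (\ref{pde}) at $\Phi^0$ is then
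\[
\mathcal L\phi=\omega^{-1}(\partial_s^2+\partial_\zeta^2)(\omega\phi).
\]

\noindent(i) Let $\phi$ be smooth, with $\mathcal L\phi\le0$, near a compact subset $K$ of the open box. We show that for arbitrary sets $D$ with $D\cup\partial D\subset K$,
\begin{equation}\label{asym}
\max_D(\pm u-\phi)\le\max_{\partial D}(\pm u-\phi)+o(1).
\end{equation}
Take the plus sign. Subtracting a small multiple of $s^2$, we may assume that $\mathcal L\phi<0$. Suppose that (\ref{asym}) fails by a fixed amount, and that the maximizers converge to $z$. Varying the parameters in (P1), we obtain profiles $\Phi^0+\eps q+O(\eps^2)$ near $z$, where $\mathcal Lq=0$. We can arrange that at $z$ the function $q$ has the same value, gradient and mixed derivative as $\phi$, and that $q_{ss}=\phi_{ss}-\frac12\mathcal L\phi$. Then $q-\phi\ge c|\cdot-z|^2$ near $z$. Claim \ref{comparison}, applied to the intersection of $D$ with a small square around $z$, gives a contradiction.

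\smallskip\noindent(ii) It follows that $U=\omega u$ satisfies (\ref{asym}) for every $\phi$ that is harmonic in $(s,\zeta)$. Pass to a subsequence along which the graphs of $U$ converge in the Hausdorff metric. The upper envelope $\overline U$ of the limit is subharmonic, and the lower envelope $\underline U$ is superharmonic. We show that they agree, by a planar argument in the manner of Serrin, \cite{Se}.

Suppose that $\overline U-\underline U=3\gamma>0$ at some point, which we take as origin. Add a constant so that $\underline U(0)=\eta$, where $\eta>0$ is small. For some $d>0$ we eventually have $U\ge0$ on $[-4d,4d]^2$. There are sites tending to $0$ at which $U\ge3\gamma$. By (\ref{asym}), their components in $\{U>2\gamma\}$ must leave $[-d,d]^2$. After a rotation by a multiple of $\pi/2$, we obtain a lattice path in $\{U>2\gamma\}$ that crosses the strip $d/2\le s\le d$ within $|\zeta|\le d$. Apply (\ref{asym}) to the part of $[d/2,d]\times[-2d,2d]$ between this path and the side $\zeta=2d$, with the harmonic function
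\[
\gamma\sin(2\pi s/d-\pi)\sinh(2\pi(2d-\zeta)/d)/\sinh8\pi .
\]
We find that $\underline U\ge c\gamma$ on $[\frac58d,\frac78d]\times[\frac54d,\frac32d]$. The mean value inequality on the disc of radius $3d$ gives $\eta\ge c\gamma$. This is false for small $\eta$.

Thus $u$ converges locally uniformly in the open box to a function $u_\infty$ with $\mathcal Lu_\infty=0$ and $|u_\infty|\le1$.

\smallskip\noindent(iii) In the edge case, $\zeta u_\infty$ extends harmonically by odd reflection. So $u_\infty$ is smooth up to $\zeta=0$, and with absolute bounds on all constants,
\begin{equation}\label{taylor}
u_\infty=a_0+a_1s+a_2(s^2-\zeta^2/3)+O(|s|^3+\zeta^3).
\end{equation}
The convergence is also locally uniform up to $\zeta=0$. Indeed, fix $|s_1|<1$ and $\eta>0$. The functions
\[
u_\infty(s_1,0)\pm\big[\eta+3d^{-2}((s-s_1)^2-\zeta^2/3)\big]
\]
are first variations of the family (P2). If first $d$ and then $d'$ is chosen small, they eventually enclose $u$ on the boundary of the set $|s-s_1|\le d$, $\zeta\le d'$. By claim \ref{comparison} they enclose $u$ inside this set as well, up to $o(1)$.

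Put $\kappa=1-2\eps a_2$. By (\ref{taylor}), $\hat m=\eps a_0+\eps a_1s+A_\kappa+O(\eps\theta^3)+o(\eps)$ for $|s|\le2\theta$ and $y\le2\theta^3$. Absorb the affine part in $x_0'$ and $v'$, and take $n'=\theta^3n$, $g'=\theta^{-1}\kappa^{-1/3}g$. Then $\sigma_{v'}=\sigma_v+o(\eps)$, and in the new frame $|\hat m-A|\le C\theta\eps+o(\eps)$. In the bulk case $u_\infty=a_0+a_1s+a_2y+O(s^2+y^2)$, and $n'=\theta n$, $g'=(1-\eps a_2)g$ give the same bound. Choose $\theta$ with $C\theta\le\frac14$. By (C), $|\hat X-\hat m|=o(\eps)$ with probability $1-1/n$.
\end{proof}

Until the end of the proof of claim \ref{local}, we assume that we are given a sequence of ensembles and edge frames such that
\begin{equation}\label{flat}
n\to\infty,\quad T=O(\tau),\quad g^{-1/200}\le\eps,\quad|\hat m-A|\le\eps\text{ on }[-2,2]\times[0,2].
\end{equation}
Here $\eps$ is a sufficiently small constant, and all statements are for large $n$. The spacing and the time scale at row $k$ are
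\[
g_k=g(n/k)^{1/3}=g_1k^{-1/3},\qquad\tau_k=kg_k^2=\tau_1k^{1/3}.
\]

\begin{claim}\label{regular}
Let $|t_1-t_0|\le\tau/2$. There are numbers $v_*$ and $\kappa_*=(1+O(\eps))\sigma_v/(ng^3)$ such that, for $k\le n^{1/2}$, $i\le k+1$ and $|t|\le3\tau_k$,
\begin{gather}
|m_i(t_1+t)-m_i(t_1)-v_*t|\le Ckg_k,\label{osc}\\
|m_1(t_1+t)-m_1(t_1)-v_*t+\tfrac12\kappa_*t^2|\le Cg_1(1+|t|/\tau_1)^{2-c},\label{parab}\\
\PP(X_k(t_1)-X_{k+1}(t_1)>xg_k)\le Ce^{-cx},\qquad x>0.\label{gap}
\end{gather}
\end{claim}

\begin{proof}
Move the frame to $t_1$, adjusting its height and slope. By (C) it is $C\eps$-flat with probability tending to one. Apply claim \ref{improve} repeatedly, with
\[
\eps^{(j+1)}=\max\big(\eps^{(j)}/2,\ (n^{(j+1)}\wedge g^{(j+1)})^{-1/200}\big),
\]
until $n^{(j)}$ falls below a large constant. Each frame is determined by values outside the preceding box, so the conditioning is legitimate. The probabilities of failure sum to at most $1/10$.

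The numbers $g^{(j)}$ grow geometrically, so $\eps^{(j)}\le C\eps(n^{(j)}/n)^c+(n^{(j)})^{-1/200}$. In step $j$ the curvature $\kappa^{(j)}=\sigma_{v^{(j)}}/(n^{(j)}(g^{(j)})^3)$ changes by a factor $1+O(\eps^{(j)})$, and the slope changes by $O(\eps^{(j)}/g^{(j)})$. Let $\kappa_*$ be the curvature of the first frame with $n^{(j)}\le n^{2/3}$, and let $v_*$ be the slope of the last frame. For $n^{(j)}\asymp k\le n^{1/2}$, summing geometric series gives
\[
\eps^{(j)}\le Ck^{-c},\quad\kappa^{(j)}=\kappa_*(1+O(k^{-c})),\quad|v^{(j)}-v_*|\le Ck^{-c}/g_k .
\]
Thus (\ref{osc}) and (\ref{parab}) hold for $X$, with random $v_*$ and $\kappa_*$. By (C), with probability $9/10$ the oscillation of $X_i-m_i$ on $[t_1-3\tau_k,t_1+3\tau_k]$ is at most $Cg_1k^{1/3}$ for all $k$ and $i\le k+1$. Choose one configuration with both properties. Its $v_*$ and $\kappa_*$ satisfy (\ref{osc}) and (\ref{parab}).

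The gap in (\ref{gap}) is a non-negative log-concave random variable. It therefore suffices to bound it by $Cg_k$ with probability $1/2$. For bounded $k$ this follows from the flat edge frames. For large $k$, take an edge frame with $2k\le n^{(j)}\le Ck$. By Taylor expansion of $A$, its box contains a bulk frame at $(k,t_1)$ with $k^{1-c/2}$ paths, spacing $\asymp g_k$, and flatness $Ck^{-c/2}$. Iterate the bulk case of claim \ref{improve} in the same way. There are $O(\log k)$ steps, and $g_k\ge k^{1/3}$. By induction the flatness parameters have a bounded sum, and the spacing stays comparable to $g_k$. The last frame has a bounded number of paths, and gives the required bound.
\end{proof}

\subsection{The cost of the ordering}

Let $t_1$ and $k$ be as in claim \ref{regular}, and let $I=[t_1-\tau_k,t_1+\tau_k]$. Let $Z$ be the probability that $k$ free bridges on $I$, with the same end points as $X_1,\dots,X_k$, are ordered and lie above $X_{k+1}$. This is the acceptance probability of \cite{CH}. We need its correct order in $k$.

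\begin{claim}\label{entropy}
We have $\E\log(1/Z)\le Ck^2$. Consequently, if $p_k(t)=\E V'(\nabla X_k(t))$ has average $\bar p$ over the steps in $I$, then
\begin{equation}\label{momentum}
\sum_I(p_k(t)-\bar p)^2\le Ck^2 .
\end{equation}
\end{claim}

\begin{proof}
Put $h=kg_k$, and let $O_i$ be the oscillation of $X_i(t)-v_*t$ on the doubled interval $2I$. By (\ref{osc}) and (C), $\E O_i^3\le Ch^3$ for $i\le k+1$. Let $b_i$ be the minimum of $X_i-X_{i+1}$ over the interior times of $I$. Let $\mathcal F_i$ be generated by all values except those of the first $i$ rows inside $2I$.

Given $\mathcal F_i$, remove the paths below row $i$. Lower the end points on $2I$ to have spacing $3g_k$, just below the highest line of slope $v_*$ that lies under $X_{i+1}$. By (M), this decreases the probability that $X_i$ exceeds the given function $X_{i+1}+h$ on $I$. Use (T), with tubes of width $g_k$ around trapezoids of height $O_{i+1}+5h$. We get
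\[
-\log\PP(b_i\ge h\,|\,\mathcal F_i)\le Ck^2(1+O_{i+1}^2/h^2).
\]
The function $x\mapsto\PP(b_i\ge x\,|\,\mathcal F_i)$ is log-concave and equals $1$ at $0$. Hence
\begin{equation}\label{pressure}
\PP(b_i<x\,|\,\mathcal F_i)\le Cxk^2h^{-1}(1+O_{i+1}^2/h^2),\qquad0<x\le h .
\end{equation}

Let $\mathcal G$ be generated by all values except those of the first $k$ rows inside $I$. Let $Z(x_1,\dots,x_k)$ be the probability that the free bridges have $i$-th gap at least $x_i$ at all interior times, for every $i\le k$. Then $\log Z(\cdot)$ is concave and differentiable, $Z(0)=Z$, and
\[
\Pi_i:=-\partial_i\log Z(0)=\lim_{x\downarrow0}x^{-1}\PP(b_i<x\,|\,\mathcal G).
\]
Fatou's lemma and (\ref{pressure}) give $\E\Pi_i\le Ck^2/h$ and $\E O_{k+1}\Pi_k\le Ck^2$. Let $d_i=2g_k$ for $i<k$, and $d_k=g_k+O_{k+1}$. Bridges within $g_k$ of their chords have gaps at least $-d_i$, so $Z(-d)\ge e^{-Ck^2}$ by (T). By concavity,
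\[
\log(1/Z)\le Ck^2+\sum_id_i\Pi_i ,
\]
and the right side has mean at most $Ck^2$.

If $\sum_I\phi=0$, then $\sum_I\phi\,V'(\nabla X_k)$ has mean zero for a free bridge. Given $\mathcal G$, the first $k$ paths have entropy $\log(1/Z)$ relative to free bridges. So (C) gives $|\sum_I\phi\,p_k|\le Ck\|\phi\|_2$, which is (\ref{momentum}).
\end{proof}

\subsection{A variance bound}

So far we only know that $\Var X_1\le CT$, whereas the true order is $\tau_1$. To improve this we integrate out some coordinates, which turns the hard constraints into springs between neighbouring rows. We then use the following form of the Brascamp--Lieb inequality.

\begin{theorem}[Magazinov and Peled, \cite{MP}]\label{MPthm}
Let $\xi$ have a log-concave density $e^{-W}$ on a Euclidean space. If $\langle\eta,(D^2W(\xi))^{-1}\eta\rangle\le R$ with probability at least $1/2$, then $\Var\langle\eta,\xi\rangle\le CR$, with $C$ absolute.
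\end{theorem}

Let $\delta=1/60$ and $J_i=[t_0,t_0+\tau_1i^{1-\delta}]$. Write $\langle\,\cdot\,\rangle_i$ for the average over $J_i$.

\begin{claim}\label{variance}
For all large odd $k$ we have $\limsup_{n\to\infty}\tau_1^{-1}\Var\langle X_k\rangle_k\le Ck^{-\delta}$. The constant may depend on $\sup T/\tau$.
\end{claim}

\begin{proof}
Let $K$ be the largest integer with $|J_K|\le\tau/4$. Then $K=o(n^{1/2})$ and $T\le C|J_K|$.

\smallskip\noindent(i) We first choose the coordinates to be integrated out. Fix an even row $i$ with $k<i\le K$. Cover $J_i$ by consecutive blocks of length $L=L_i=\lceil g_i^2i^\delta\rceil$. Group them into windows of $4\lceil i^{2/3-2\delta}\rceil$ blocks, so that a window has length $B\asymp\tau_1i^{-\delta}$. A \emph{tent} is a function $\phi$ on row $i$ that rises linearly from $0$ to $1$ over one block, returns to $0$ over the next, and vanishes elsewhere. Put $Q_\phi=\sum\nabla\phi\,V'(\nabla X_i)$. Then $\E Q_\phi$ is the difference of the averages of $p_i$ over the two blocks.

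Call a window good if its first half contains a tent with $\E Q_\phi\le L^{-1/2}$, and its second half contains a tent with $\E Q_\phi\ge-L^{-1/2}$. In each good window choose one tent of each kind, and call them its upper and its lower tent.

In one half of a bad window, the block averages of $p_i$ are monotone with steps larger than $L^{-1/2}$. Such a window contributes at least $c(B/L)^3\ge ci^{2-6\delta}$ to (\ref{momentum}). So an interval of length $\tau_i$ contains at most $Ci^{6\delta}$ bad windows. Attach each run of bad windows to an adjacent good window. This covers $J_i$ by cells, each with one good window. Their lengths $l$ satisfy
\begin{equation}\label{cells}
\sum l^3\le C|J_i|B^2+C\frac{|J_i|}{\tau_i}(i^{6\delta}B)^3\le C|J_i|B^2,
\end{equation}
because $17\delta<1/3$.

Row $i$ has at most $Ci$ chosen tents. If $k$ is large, then (C) and (\ref{gap}) show that, with probability at least $1/2$, all chosen tents in all rows satisfy
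\begin{equation}\label{good}
|Q_\phi-\E Q_\phi|\le L^{-1/2}i^{\delta/4},\qquad X_{i-1}-X_{i+1}\le L^{1/2}i^{-\delta/4}\ \text{ at the apex of }\phi .
\end{equation}

\smallskip\noindent(ii) Write $X=\xi+\sum a_\phi\phi$, where $\xi$ is orthogonal to all chosen tents for the form $\sum\nabla x\nabla x'$. The density $e^{-W}$ of $\xi$ is log-concave. Given $\xi$, the variables $a_\phi$ are independent. Each has a density $\varrho$ proportional to $e^{-\mathcal H(a)}$ on an interval $(a_-,a_+)$. Here $\mathcal H(a)$ is the sum of $V(\nabla(\xi_i+a\phi))$ over the two blocks, and
\[
a_+=\min_{\phi(t)>0}\frac{\xi_{i-1}(t)-\xi_i(t)}{\phi(t)},\qquad
a_-=\max_{\phi(t)>0}\frac{\xi_{i+1}(t)-\xi_i(t)}{\phi(t)}.
\]
Up to a constant, $W$ is the sum of the functions $\Psi_\phi=-\log\int_{a_-}^{a_+}e^{-\mathcal H}$ and of $V(\nabla\xi)$ over the remaining steps. Almost surely the extremal times are unique, so $a_\pm$ are locally affine in $\xi$.

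Replace $\xi$ by $\xi+\eta\psi$. Let $S_\eta$ be the increasing map that transports $\varrho$ to the perturbed density, and let $u=\partial_\eta S_\eta|_{\eta=0}$. For every $a$,
\[
\Psi_\phi(\xi+\eta\psi)-\Psi_\phi(\xi)=\mathcal H_\eta(S_\eta(a))-\mathcal H_0(a)-\log S_\eta'(a).
\]
Differentiate twice in $\eta$ and integrate against $\varrho$. The terms with $\partial_\eta^2S_\eta$ combine to boundary terms, which vanish since $a_\pm$ are affine. With sums over the two blocks, we obtain
\begin{align*}
D^2\Psi_\phi(\psi,\psi)&=\int\Big[u'^2+\sum V''\cdot(\nabla\psi_i+u\nabla\phi)^2\Big]\varrho\,da\\
&\ge c\sum(\nabla\psi_i)^2+c\int(u'^2+u^2/L)\varrho\,da .
\end{align*}

Let $\phi$ be an upper tent, and assume (\ref{good}). Then $a_+-a_-\le L^{1/2}i^{-\delta/4}$. Since $\mathcal H'(a_\phi)=Q_\phi$ and $0\le\mathcal H''\le C/L$, we have $\mathcal H'\le CL^{-1/2}i^{\delta/4}$ on the whole interval. Hence $\varrho(a)\le C\varrho(a')$ for $a\le a'$. Integrating the inequality $u(a_+)^2\le2u(a)^2+2(a_+-a_-)\int_a^{a_+}u'^2$ against $\varrho$ gives
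\[
u(a_+)^2\le C\int(u^2+Lu'^2)\varrho\,da .
\]
If $t_\phi$ is the time at which $a_+$ is attained, then $u(a_+)=(\psi_{i-1}-\psi_i)(t_\phi)/\phi(t_\phi)$, and $\phi\le1$. Lower tents are treated in the same way, with row $i+1$. On the event (\ref{good}) we conclude that
\begin{equation}\label{springs}
D^2W(\psi,\psi)\ge c\sum_i\mathcal E_i,\qquad
\mathcal E_i=\sum_t(\nabla\psi_i(t))^2+\sum_{\phi\text{ in row }i}\frac{(\psi_i-\psi_{i\mp1})(t_\phi)^2}{L_i}.
\end{equation}

\smallskip\noindent(iii) Let $k\le i<K$. One of the rows $i$, $i+1$ is even, and each of its cells contains a term of (\ref{springs}) that links the two rows. On a cell of length $l$, the function $(\psi_i-\psi_{i+1})^2$ is thus at most $Cl$ times the part of $\mathcal E_i+\mathcal E_{i+1}$ that belongs to the cell. By (\ref{cells}) and the Cauchy--Schwarz inequality,
\[
|\langle\psi_i-\psi_{i+1}\rangle_i|^2\le C\frac{B^2}{|J_i|}(\mathcal E_i+\mathcal E_{i+1})\le C\tau_1i^{-1-\delta}(\mathcal E_i+\mathcal E_{i+1}).
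\]
Also,
\[
|\langle\psi_{i+1}\rangle_i-\langle\psi_{i+1}\rangle_{i+1}|^2\le Ci^{-2}|J_{i+1}|\mathcal E_{i+1}\le C\tau_1i^{-1-\delta}\mathcal E_{i+1}.
\]
Put $\mathcal E=\sum_i\mathcal E_i$, and choose $j\in[K/2,K]$ with $\mathcal E_j\le2\mathcal E/K$. Since $\psi_j(0)=0$, we have $\langle\psi_j\rangle_j^2\le T\mathcal E_j\le C\tau_1K^{-\delta}\mathcal E$. Summing the two bounds above from $k$ to $j$, again with the Cauchy--Schwarz inequality, gives
\[
\langle\psi_k\rangle_k^2\le C\tau_1k^{-\delta}D^2W(\psi,\psi).
\]
As $k$ is odd, $X_k=\xi_k$. The claim now follows from theorem \ref{MPthm}.
\end{proof}

\subsection{Proof of the theorem}

\begin{claim}\label{local}
Assume (\ref{flat}), and take $v_*,\kappa_*$ from claim \ref{regular} with $t_1=t_0$. Define $\mathsf a,\mathsf b$ by (\ref{scales}), with $v_*,\kappa_*$ in place of $v,\kappa$. Then (\ref{limit}) holds with $t_0$ in place of $sT$.
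\end{claim}

\begin{proof}
We have $\mathsf a\asymp g_1$ and $\mathsf b\asymp\tau_1\to\infty$. Put
\[
\mathcal X_i(t)=\mathsf a^{-1}\big(X_i(t_0+\mathsf bt)-m_1(t_0)-v_*\mathsf bt\big).
\]
Each $\mathcal X_i(t)$ is tight. This follows from claim \ref{variance} for one value of $k$, together with (C), (\ref{osc}) and (\ref{gap}). These variables are log-concave, so all their moments are bounded.

Fix $k$ and consider the interval $I$ of claim \ref{entropy}. Given everything else, the first $k$ paths on $I$ have density at most $1/Z$ with respect to free bridges, and $1/Z$ is tight. By (L) and (C), the rescaled free bridges converge to Brownian bridges of variance $2$. The rescaled intervals exhaust $\R$ as $k\to\infty$. Hence $\mathcal X$ is tight, and in any subsequential limit the first $k$ paths are absolutely continuous with respect to independent Brownian bridges with the same end points. Brownian bridges do not touch without crossing, so the limit is strictly ordered. The limiting acceptance probabilities are then positive, and the ordering events are continuity sets. Therefore the Gibbs property passes to the limit, as in \cite{CH}.

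In the limit, (\ref{parab}) gives $\E\mathcal X_1(t)=-t^2+O((1+|t|)^{2-c})$, and (C) gives $\Var\mathcal X_1(t)\le C(1+|t|)$. By theorem \ref{AHthm}, $\mathcal X_i(t)=\mathcal A_i(t)-t^2+\alpha+\beta t$. By independence and claim \ref{variance}, $\Var(\alpha+\beta u_k)\le Ck^{-\delta}$ for large odd $k$, where $u_k\to\infty$ is the rescaled midpoint of $J_k$. Hence $\beta$ is deterministic, and then so is $\alpha$. Finally, $\E\mathcal X_1(t)$ converges pointwise, and by concavity locally uniformly. Subtracting it gives (\ref{limit}).
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Let $s\in(s_-,s_+)$. By claim \ref{PT}, for small fixed $r$ the frames (\ref{macroframe}) with $s_0=s$ satisfy (\ref{flat}). Here $\eps=\eps(r)\to0$ as $r\to0$, locally uniformly in $s$. Claim \ref{local} gives (\ref{limit}), with a slope $v_*$ and with
\[
\kappa_*=(1+O(\eps(r)))\,k_r(s)\frac H{T^2},\qquad k_r(s)=\frac{\nu([s-r,s+r])}{2r}.
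\]
By (\ref{osc}), $v_*$ is within $o(1)$ of the slope of the chord of $m_1$ over $[t_0,t_0+\tau_1]$. Since $m_1$ is concave and $f$ is differentiable at $s$, we get $v_*-v\to0$.

The scale $\mathsf a$ in (\ref{limit}) is unique up to a factor $1+o(1)$, and hence so is $\kappa_*$. It follows that $k_r/k_{r'}=1+O(\eps(r)+\eps(r'))$. So the continuous functions $k_r$ converge locally uniformly to a positive continuous function, which must be the density of $\nu$. Thus $f$ is $C^2$ with $f''<0$, and $\kappa_*/\kappa\to1$.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor}]
After a tilt we may assume that $X_1(0)=X_1(T)=0$. Take $H=\sqrt{NT}$. By concavity, (M) and (\ref{melonrough}), every subsequence has a further subsequence along which $m_1(sT)/H$ converges uniformly on $[0,1]$, say to $f$. We show that $\lambda=f'(0+)$ is infinite.

Suppose not, and fix $\eta>0$. There is an $s_1>0$ such that, for all small $y$ and large $T$, we have $m_{yN}(sT)/H\ge(\lambda-\eta)s$ for some $s\ge s_1$. If $\lambda<\eta$, we can take $s=1$. Otherwise the line $(\lambda-\eta)s$ dominates $f$ at both ends, while $f$ exceeds it somewhere by an amount $2\gamma>0$. By (\ref{outlier}), row $yN$ then exceeds the line by $\gamma$ somewhere, and this cannot happen near $s=0$.

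Now use (\ref{push}) with $h=yN$ at the time $MyT$, where $M$ is a large constant. It gives
\[
\lambda My\ge f(My)\ge(\lambda-\eta)My-Cy+c\sqrt M\,y .
\]
This is false if first $M$ is chosen large and then $\eta$ small.

Thus $f'(0+)=\infty$, and in the same way $f'(1-)=-\infty$. Hence $(s_-,s_+)=(0,1)$, and theorem \ref{main} applies along the subsequence. To get constants that do not depend on the subsequence, put $\mathsf a^2=\Var X_1(sT)/\Var\mathcal A_1(0)$ and $\mathsf b=2\mathsf a^2/\sigma_v^2$, with $v=\nabla m_1(sT)$. Along each subsequence these are asymptotic to the constants (\ref{scales}), which have the stated orders.
\end{proof}

\subsection{Some remarks about the assumptions}

The absence of a wall below the last path was used only to obtain (\ref{many}). Theorem \ref{main} therefore also holds for walks above an arbitrary fixed wall, provided that $N\ge cH^2/T$.

The straight pieces of $f$ have to be excluded. For instance, a top path that starts and ends far above the others is asymptotically a single Brownian bridge. We make no claim at the points $s_\pm$. We have not computed $f$ either; the theorem applies to every subsequential limit in (\ref{shape}).

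The bounds on $V''$ enter through (C) and through the Hessian estimate (\ref{springs}), and the use of Pr\'ekopa's theorem requires a continuous state space. So the proof does not cover walks on a lattice. It also leaves open the watermelon with $N/T\to\infty$.

\end{document}
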